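\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Span}{\mathcal{S}}
\newcommand{\e}{\epsilon}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\term}[1]{\emph{\textbf{#1}}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

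\title{Elliptic Minimization in Lipschitz Connected Metric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the anisotropic Plateau problem for $m$-dimensional sets in every compact metric space which is locally Lipschitz $(m-1)$-connected. No Euclidean embedding, doubling condition or dimension bound is assumed. For each $m\ge2$ the result becomes false if $m-1$ is replaced by $m-2$. For homological spanning conditions, compactness of the ambient space can be relaxed. In particular, Reifenberg's problem has a solution in every Hadamard space and, when $m=2$, in every dual Banach space.
\end{abstract}
\maketitle

\section{Introduction}

In Reifenberg's form of Plateau's problem \cite{Rei}, the competitors are compact sets and area is Hausdorff measure. A competitor spans a bounding set $A$ if certain prescribed \v{C}ech cycles of $A$ bound in it. Almgren \cite{Alm} replaced Hausdorff measure by an elliptic functional, whose density depends on position and on the tangent plane.

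These functionals are not lower semicontinuous under Hausdorff convergence, so a minimizing sequence must be repaired before its limit is of any use. The usual tools for the repair are cones and Federer--Fleming projections, and they have kept the theory close to Euclidean space. By contrast, the corresponding problems for currents \cite{AK,Wen} and for discs \cite{LW} have been solved in large classes of metric spaces.

In this paper we prove that a single intrinsic property of the ambient space suffices for sets: small Lipschitz spheres of dimension less than $m$ should bound Lipschitz balls, with a proportional constant. We also show that the hypothesis on spheres of dimension $m-1$ cannot be dropped.

\subsection{Earlier results}
Our starting point is the following theorem of Harrison and Pugh.

\medskip\noindent\textbf{Theorem} \cite{HP}. \emph{Suppose the compact space $C$ embeds isometrically in some $\R^n$ as a uniform localizable Lipschitz neighborhood retract. Then every elliptic functional attains its minimum on every non-empty spanning collection of rectifiable surfaces in $C$.}\medskip

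``Uniform localizable'' means that each small Euclidean ball centered on $C$ can be retracted onto its intersection with $C$, with a uniform Lipschitz constant. The case of general Lipschitz neighborhood retracts is left open in \cite{HP}.

In $\R^n$, existence under other axioms was proved by De Lellis, De Rosa and Ghiraldin \cite{DDG1}, by De Philippis, De Rosa and Ghiraldin \cite{DDG2}, and by Fang and Kolasi\'nski \cite{FK}, who admit unrectifiable competitors. Fang \cite{Fang1} treated arbitrary coefficient groups. Liang \cite{Liang} minimized Hausdorff measure under a topological spanning condition in compact Lipschitz neighborhood retracts of $\R^n$. The only infinite-dimensional result we know of is Fang's solution of Reifenberg's problem in Hilbert space \cite{Fang2}.

\subsection{What is new}

\subsubsection{\textbf{Ambient spaces}}
Theorem \ref{thm:main} holds in every compact locally Lipschitz $(m-1)$-connected space. This class contains all compact Lipschitz neighborhood retracts of $\R^n$, localizable or not. It also contains those of any Banach space, and all compact $\mathrm{CAT}(0)$ spaces, of finite or infinite dimension. The degree of connectivity is optimal (Theorem \ref{thm:sharp}).

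\subsubsection{\textbf{Non-compact spaces}}
Theorem \ref{thm:noncompact} solves Reifenberg's problem, with arbitrary coefficients, in spaces which need not be locally compact. It extends the Hilbert space case to all Hadamard spaces, and applies also to Heisenberg groups and dual Banach spaces (Corollary \ref{cor:examples}).

\subsubsection{\textbf{Limitations}}
As in \cite{HP}, ellipticity is a hypothesis. We verify it for Gromov's mass$^*$ in all spaces, and for Hausdorff measure when $m\le2$ or the tangent norms are Euclidean. For $m\ge3$ and general norms, ellipticity of Hausdorff measure is a form of Busemann's problem on the minimality of flat discs (see \cite{BI}), which we do not settle. We do not treat the variant of the axioms of \cite{HP} for Riemannian manifolds in which only isotopies are allowed. Nor do we cover the non-compact competitors of \cite{FK}, or the classes of \cite{DDG2} which are not closed under limits.

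\subsection{Methods}
The main step is Theorem \ref{thm:ext}, a dimension-free substitute for the Federer--Fleming projection. It extends maps into $C$ with a bound on the measure of the image. The deformation theorem of Basso, Wenger and Young \cite{BWY} for currents in Lipschitz connected spaces requires finite Nagata dimension. We avoid this by using a weighted, discrete version of the minimal separating sets of Papasoglu \cite{Pap} (see also \cite{Nab}). Alpert \cite{Alp} used such sets to count top-dimensional simplices in a manifold. Our count loses a small power of the density ratio, through a choice of good balls in the manner of Gromov \cite{Gro83}, and the loss is summable over Whitney scales.

The rest follows the plan of \cite{Alm,HP}: lower density bounds, then rectifiability, then semicontinuity. Bate's perturbation theorem \cite{Bate} takes the place of the Besicovitch--Federer theorem. The use of ultrapowers in the non-compact case follows Wenger \cite{Wen}.

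\section*{Notation}
The integer $m\ge1$ is fixed. For a subset $X$ of a metric space,
\begin{itemize}
\item $B(p,r)$ is the closed ball, and $X(p,r)=X\cap B(p,r)$;
\item $\cN(X,\e)$ is the open $\e$-neighborhood of $X$;
\item $\cH^m$ is Hausdorff measure, and $\cH^m_\eta$ is its approximation by covers of mesh at most $\eta$;
\item $|\cdot|$ denotes Lebesgue measure of subsets of $\R^m$, and $\alpha_m$ is the measure of the unit ball;
\item ``rectifiable'' means countably $\cH^m$-rectifiable, and $X^r$, $X^u$ are the rectifiable and purely unrectifiable parts of a Borel set of $\sigma$-finite measure;
\item $\Theta^*(\mu,p)=\limsup_{r\to0}\mu(B(p,r))/(\alpha_mr^m)$.
\end{itemize}
For a finite Borel measure $\mu$ and a Borel set $S$ we use the following facts \cite[2.10.19]{Fed}.
\begin{enumerate}[label=(D\arabic*)]
\item If $\Theta^*(\mu,\cdot)>\theta$ on $S$, then $\mu(S)\ge\theta\cH^m(S)$. In particular $\Theta^*(\mu,\cdot)<\infty$ $\cH^m$-a.e.
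\item If $\Theta^*(\mu,\cdot)<\theta$ on $S$, then $\mu(S)\le2^m\theta\cH^m(S)$.
\item $\mu(B(p,r)\setminus S)=o(r^m)$ at $\cH^m$-a.e.\ $p\in S$.
\item If $\cH^m(S)<\infty$, then $\Theta^*(\cH^m\lfloor_S,p)\ge2^{-m}$ at $\cH^m$-a.e.\ $p\in S$.
\end{enumerate}

\section{Definitions and Main Results}

\begin{defn}
A metric space $C$ is \term{locally Lipschitz $k$-connected} if there are $\lambda\ge1$ and $r_0>0$ with the following property. For $0\le j\le k$ and $L\le r_0$, every $L$-Lipschitz map $S^j\to C$ extends to a $\lambda L$-Lipschitz map on the unit ball of $\R^{j+1}$. If $r_0=\infty$ we omit the word ``locally.''
\end{defn}

A \term{chart} is a bi-Lipschitz map $\phi:K\to C$ with $K\subset\R^m$ compact. We recall three results of Kirchheim \cite{Kir}. A rectifiable Borel set is, up to a null set, a countable disjoint union of images of charts. For a.e.\ $z\in K$ there is a norm $\|\cdot\|_z$ on $\R^m$ such that
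\begin{equation}\label{eq:md}
d(\phi(v),\phi(w))=\|v-w\|_z+o(|v-z|+|w-z|),\qquad v,w\in K.
\end{equation}
Finally, $\cH^m(\phi(S))=\int_SJ(\|\cdot\|_z)\,dz$, where $J(\|\cdot\|)=\alpha_m/|\{v:\|v\|\le1\}|$.

An \term{area functional} on $C$ is a Borel measure $\F$ with $a\cH^m\le\F\le b\cH^m$, where $0<a\le b<\infty$. The functionals $\int_Xf(p,T_pX)\,d\cH^m$ of \cite{HP}, with $f$ measurable and $a\le f\le b$, are of this kind once they are extended by $b\cH^m$ on purely unrectifiable sets and by $\infty$ on sets which are not $\sigma$-finite.

Another example is Gromov's \term{mass$^*$} \cite{Gro83}, which we denote by $\M^m$. On rectifiable sets it is obtained by replacing $J$ with
\[
J^*(\|\cdot\|)=\max\{|\det(l_1,\dots,l_m)|:\ l_j\text{ linear},\ |l_j|\le\|\cdot\|\}.
\]
We extend it by $\cH^m$ on purely unrectifiable sets, and by $\infty$ as before. Since $J^*$ is monotone in the norm, $1$-Lipschitz maps do not increase the mass$^*$ of rectifiable sets. Since $J^*=J$ for Euclidean norms, $\M^m=\cH^m$ if $C$ has \term{Euclidean tangents}, meaning that $\|\cdot\|_z$ is a.e.\ Euclidean for every chart.

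\subsection{Ellipticity}
Let $D\subset\R^m$ be a closed ball for some norm. A continuous map $\pi:Z\to D$ is \term{essential} if its restriction $\pi^{-1}(\partial D)\to\partial D$ has no continuous extension $Z\to\partial D$. Almgren's condition says that a small flat disc is no more expensive than a set which does not retract onto its boundary. We express this without reference to a linear ambient space.

\begin{defn}\label{def:ell}
An area functional $\F$ is \term{elliptic} if the following holds for every chart $\phi:K\to C$ and every Lipschitz $\pi:C\to\R^m$ with $\pi\circ\phi=\id$. For a.e.\ $z\in K$ there is a norm on $\R^m$, with closed balls $D_r$ of radius $r$ about $z$, such that
\begin{equation}\label{eq:ell}
\F(Z_i)\ge\F(\phi(K\cap D_{r_i}))-o(r_i^m)
\end{equation}
whenever $r_i\to0$ and $Z_i\subset\pi^{-1}(D_{r_i})$ are compact rectifiable sets of finite measure satisfying
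\begin{enumerate}
\item $\sup_{x\in Z_i}d(x,\phi(K))=o(r_i)$; and
\item $\pi:Z_i\to D_{r_i}$ is essential.
\end{enumerate}
If this holds without assuming the $Z_i$ rectifiable, $\F$ is \term{fully elliptic}.
\end{defn}

\subsection{Spanning conditions}
Fix a compact set $A\subset C$, possibly empty. For compact $X\supset A$, let $X^\dagger$ consist of $A$ and those $p\in X\setminus A$ with $\cH^m(X(p,r))>0$ for all $r>0$. Then $X^\dagger$ is compact and $\cH^m(X\setminus X^\dagger)=0$. We call $X$ a \term{surface} if $X=X^\dagger$ and $\cH^m(X\setminus A)<\infty$. A surface is called rectifiable if $X\setminus A$ is.

\begin{defn}\label{def:span}
A collection $\Span$ of surfaces is a \term{spanning collection} if, for some $\delta_0>0$, the following axioms hold.
\begin{enumerate}
\item Let $X\in\Span$, and let $g:X\to C$ be continuous, fix $A$, and move points by less than $\delta_0$. If $g(X)\setminus X$ is rectifiable and of finite measure, then $g(X)$ contains an element of $\Span$.
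\item Let $X_k\in\Span$ converge to $X_0$ in the Hausdorff distance. If $X_0\setminus A$ is rectifiable and of finite measure, then $X_0$ contains an element of $\Span$.
\end{enumerate}
\end{defn}

Our main result is the following.

\begin{thm}\label{thm:main}
Let $C$ be a compact, locally Lipschitz $(m-1)$-connected metric space, let $A\subset C$ be closed, and let $\Span$ be a non-empty spanning collection. Suppose either that $\F$ is elliptic and the elements of $\Span$ are rectifiable, or that $\F$ is fully elliptic. Then $X\mapsto\F(X\setminus A)$ attains its minimum on $\Span$.

Moreover, there are $\bc,r_2>0$ such that every minimizer $X$ is rectifiable and satisfies $\cH^m(X(p,r))\ge\bc r^m$ for $p\in X\setminus A$ and $r\le\min\{r_2,d(p,A)/2\}$.
\end{thm}

The basic example is Reifenberg's. Let $A\neq\emptyset$, and let $\cL$ be a subset of the reduced \v{C}ech homology group $\check H_{m-1}(A)$, with coefficients in any abelian group. A compact set $X\supset A$ \term{spans $\cL$} if the inclusion $A\to X$ sends $\cL$ to zero. The surfaces spanning $\cL$ form a spanning collection, by functoriality and the following standard lemma.

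\begin{lem}\label{lem:cech}
\begin{enumerate}
\item If $X$ spans $\cL$, so does $X^\dagger$.
\item Suppose $X_k\to X_0$ in a compact metric space, and continuous maps $\iota_k:A\to X_k$ converge uniformly to $\iota_0:A\to X_0$. If every $\iota_k$, $k\ge1$, sends $\cL$ to zero, so does $\iota_0$.
\end{enumerate}
\end{lem}

\begin{proof}
A \v{C}ech class of a compact space vanishes if its image under every map $f$ to a finite polyhedron $Q$ vanishes.

(a) Given $f:X^\dagger\to Q$, attach to $Q$ a cone on its $(m-2)$-skeleton. The result $Q'$ is $(m-2)$-connected, and $H_{m-1}(Q)\to H_{m-1}(Q')$ is injective. The null set $X\setminus X^\dagger$ has topological dimension at most $m-1$ \cite[Ch.~VII]{HW}. By the Kuratowski--Dugundji extension theorem \cite[Ch.~V]{Hu}, $f$ extends to a map $X\to Q'$. Hence $f$ annihilates the image of $\cL$.

(b) A map $f:X_0\to Q$ extends to a neighborhood of $X_0$. For large $k$ this neighborhood contains $X_k$, and $f\circ\iota_k$ is homotopic to $f\circ\iota_0$.
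\end{proof}

For a non-principal ultrafilter $\omega$, the ultrapower $C^\omega$ is the space of bounded sequences in $C$ with the distance $\lim_\omega d(x_k,y_k)$, sequences at distance zero being identified. It contains $C$ as the constant sequences.

\begin{thm}\label{thm:noncompact}
Let $C$ be locally Lipschitz $(m-1)$-connected, and suppose there is a $1$-Lipschitz retraction $C^\omega\to C$ for some $\omega$. Let $A\subset C$ be compact and non-empty, and let $\cL\subset\check H_{m-1}(A)$. Let $\F=\M^m$, or let $m\le2$ and $\F=\cH^m$. If the infimum of $\F(X\setminus A)$ over all compact sets spanning $\cL$ is finite, then it is attained by a rectifiable surface.
\end{thm}

\begin{cor}\label{cor:examples}
If the infimum of $\cH^m(X\setminus A)$ over all compact sets spanning $\cL$ is finite, then it is attained in each of the following cases.
\begin{enumerate}
\item $C$ is a Hadamard space and $m$ is arbitrary.
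\item $C$ is the sub-Riemannian Heisenberg group of dimension $2n+1$ and $m\le n$.
\item $C$ is a dual Banach space or an injective metric space and $m\le2$.
\end{enumerate}
\end{cor}

\begin{proof}
The spaces in (a) and (c) are Lipschitz $k$-connected for all $k$, and the Heisenberg group is Lipschitz $(n-1)$-connected \cite{WY}. The retraction is given by nearest-point projection in (a), by properness in (b), and by weak$^*$ limits or injectivity in (c). In a Hadamard space the quadrilateral inequality passes through \eqref{eq:md} to $\|\cdot\|_z$ at density points of $K$, and forces the parallelogram law. The Heisenberg group has Euclidean tangents by Pansu's differentiability theorem. So $\cH^m=\M^m$ in (a) and (b).
\end{proof}

\begin{thm}\label{thm:sharp}
For each $m\ge2$ there are a compact Lipschitz $(m-2)$-connected set $C\subset\R^{m+2}$ and a round $(m-1)$-sphere $A\subset C$ with the following property. The infimum of $\cH^m(X\setminus A)$ over compact $X\subset C$ spanning the fundamental class of $A$ is finite and is not attained.
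\end{thm}

\subsection{Examples of elliptic functionals}
We first check that Theorem \ref{thm:main} contains the theorem of \cite{HP} for collections closed under Lipschitz deformations. A compact Lipschitz neighborhood retract $C\subset\R^n$ is locally Lipschitz $k$-connected for all $k$: fill a small sphere by a cone, and retract.

Ellipticity in \cite[\S2.1]{HP} means the following. At a.e.\ point $p$ of each rectifiable subset of $C$ of finite measure, with tangent plane $E$,
\begin{equation}\label{eq:HP}
(f(p,E)-o(1))\,\alpha_mr^m\le\F(Z'\cap C)+b\cH^m(Z'\setminus C)\qquad(r\to0)
\end{equation}
uniformly over closed rectifiable $Z'\subset B(p,r)\subset\R^n$ which meet $\partial B(p,r)$ in $E\cap\partial B(p,r)$ and do not retract onto that sphere. The collections of \cite[\S2.2]{HP} consist of rectifiable surfaces. They contain $g(X)^\dagger$ whenever they contain $X$ and $g:C\to C$ is Lipschitz and homotopic to the identity relative to $A$. They also contain $X_0^\dagger$ for $X_0$ as in Definition \ref{def:span}(b).

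\begin{prop}\label{prop:HP}
If $C\subset\R^n$ is a compact Lipschitz neighborhood retract, such functionals are elliptic and such collections are spanning collections in our sense.
\end{prop}

\begin{proof}
Let $z$ be a density point of $K$ at which $\phi$ is differentiable, and put $p=\phi(z)$. Identify $\R^m$ with the affine plane $E$ through the first-order Taylor polynomial of $\phi$ at $z$, so that $D_r=E(p,r)$. For a.e.\ $z$, \eqref{eq:HP} holds and $\F(\phi(K\cap D_r))=f(p,E)\alpha_mr^m+o(r^m)$.

Let $Z=Z_i$ and $r=r_i$ be as in Definition \ref{def:ell}. Then $|x-\pi(x)|=o(r)$ on $Z$, and we may assume $\cH^m(Z)\le\theta r^m$ for a fixed $\theta$. Fix $N\ge3$ and put $u=|\pi-p|$. For some $s\in[r-2r/N,\,r-r/N]$, the shell $Z\cap\{s-r/N^2<u<s\}$ has measure at most $\theta r^m/N$. Let $\chi(u)$ rise linearly from $0$ to $1$ across this shell, and set
\[
\Psi=\id+\chi(u)(\pi-\id),\qquad Z'=\Psi(Z)\cup\overline{D_r\setminus D_s}.
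\]
For large $i$, the Lipschitz constant of $\Psi$ on $Z$ has a bound independent of $N$, and $Z'\subset B(p,r)$ meets $\partial B(p,r)$ exactly in $\partial D_r$. A retraction $Z'\to\partial D_r$, composed with $\Psi$, would show that $\pi|_Z$ is not essential. So \eqref{eq:HP} applies. As $\cH^m(Z'\setminus Z)=O(r^m/N)$ and $N$ is arbitrary, \eqref{eq:ell} follows.

For the second assertion we only need Axiom (a). Let $\varpi$ be a Lipschitz retraction of $\cN(C,3\delta_0)$ onto $C$. Extend $g-\id$ to a continuous $v:C\to\R^n$ with $|v|\le\delta_0$, and approximate $v$ uniformly by Lipschitz maps $v_j$ vanishing on $A$. The maps $g_j=\varpi\circ(\id+v_j)$ are Lipschitz and homotopic to the identity relative to $A$. A subsequence of $g_j(X)^\dagger\in\Span$ converges to a set $X_0\subset g(X)$, and $X_0^\dagger\in\Span$.
\end{proof}

The next proposition uses a theorem of Bate and Weigt \cite[Theorem 1.2]{BW}: \emph{if $P$ is a purely unrectifiable subset of finite measure of a complete metric space, then the maps $\xi$ with $|\xi(P)|=0$ are uniformly dense among the bounded $1$-Lipschitz maps to $\R^m$.} It is needed only for unrectifiable competitors. For a similar use of such perturbations, see \cite{BMW}.

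\begin{prop}\label{prop:ell}
In every metric space $\M^m$ is fully elliptic, and so is $\cH^m$ if $m\le2$. The same is true after multiplication by a lower semicontinuous weight with values in $[a,b]$.
\end{prop}

\begin{proof}
Note that $\cH^1=\M^1$. Let $\F$ be $\M^m$ or $\cH^2$, and let $J_\F$ be the corresponding $J^*$ or $J$. Given a norm $\|\cdot\|$ and $\e>0$, there are linear functionals $l_1,\dots,l_N$ of norm at most $1$, and weights $c_I\ge0$ indexed by the $m$-element sets $I\subset\{1,\dots,N\}$, such that
\begin{equation}\label{eq:cal}
\sum_Ic_I|\det l_I|\ge J_\F(\|\cdot\|)-\e,\qquad\sum_Ic_I|\det l'_I|\le J_\F(\|\cdot\|').
\end{equation}
Here $\|\cdot\|'$ is any other norm, and the $l'_j$ are any functionals with $|l'_j|\le\|\cdot\|'$.

For $J^*$, take $N=m$ and $c_I=1$. For $\cH^2$, Burago and Ivanov \cite[Proposition 2.2]{BI} prove the following for a symmetric convex polygon $\Pi$. If $l_j\le1$ on $\Pi$, $p_j\ge0$ and $\sum p_j=1$, then $\sum_{j<k}p_jp_k|\det(l_j,l_k)|\le1/|\Pi|$. Equality holds when the $l_j$ define the pairs of opposite sides and the $p_j$ are the corresponding fractions of the area. Approximating unit balls by polygons gives \eqref{eq:cal}.

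Let $z$ satisfy \eqref{eq:md} and be a Lebesgue point of $v\mapsto1_K(v)J_\F(\|\cdot\|_v)$. We use the norm $\|\cdot\|_z$, both for the discs $D_r$ and in \eqref{eq:cal}. Let $Z=Z_i$ and $r=r_i$. By \eqref{eq:md}, $\|\pi(x)-\pi(y)\|_z\le d(x,y)+o(r)$ on $Z$. Therefore the $1$-Lipschitz functions
\[
\xi_j(x)=\min_{y\in Z}\big(l_j(\pi(y))+d(x,y)\big)
\]
are within $o(r)$ of $l_j\circ\pi$ on $Z$. If $\det l_I\ne0$, then $\Xi=l_I^{-1}\circ\xi_I$ is within $\e r/2$ of $\pi$ for large $i$.

Every continuous $\Xi':Z\to\R^m$ within $\e r$ of $\pi$ covers the interior of $D_{(1-\e)r}$. Indeed, suppose it omits such a point $v$. On $\pi^{-1}(\partial D_r)$, the linear homotopy from $\pi-z$ to $\Xi'-v$ avoids $0$. Borsuk's homotopy extension theorem then shows that $\pi$ is not essential.

We claim that $|\Xi(Z^r)|\ge|D_{(1-\e)r}|$. Choose disjoint compact sets $R\subset Z^r$ and $P\subset Z^u$ with $\cH^m(Z\setminus(R\cup P))<\tau$, and a Lipschitz function $0\le\chi\le1$ equal to $0$ on $R$ and to $1$ on $P$. Let $L$ be the Lipschitz constant of $\Xi$. By \cite{BW} there is an $L$-Lipschitz $\Xi''$ with $|\Xi''(P)|=0$, so close to $\Xi$ that $\Xi'=\Xi+\chi(\Xi''-\Xi)$ is $(L+1)$-Lipschitz and within $\e r$ of $\pi$. Then
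\[
|D_{(1-\e)r}|\le|\Xi'(Z)|\le|\Xi(R)|+(L+1)^m\tau,
\]
and we let $\tau\to0$.

In any chart of $Z^r$, the derivatives of the $\xi_j$ a.e.\ have norm at most $1$ with respect to the norms of that chart. So the area formula and \eqref{eq:cal} give
\[
\F(Z)\ge\sum_Ic_I|\xi_I(Z^r)|\ge\sum_Ic_I|\det l_I|\,|D_{(1-\e)r}|\ge(J_\F(\|\cdot\|_z)-\e)\,|D_{(1-\e)r}|.
\]
This proves \eqref{eq:ell}. A lower semicontinuous weight $f$ is at least $f(\phi(z))-o(1)$ on $Z_i$, so the weighted case follows by taking $z$ to be a Lebesgue point of the weighted density as well.
\end{proof}

\section{Constructions}\label{sec:con}

In \S\S\ref{sec:con}--\ref{sec:lsc}, $C$ is locally Lipschitz $(m-1)$-connected, and need not be compact unless we say so. The letter $c$ denotes constants depending only on $m,\lambda,a,b$. The constant $c_L$ may also depend on $L$. We begin with two standard lemmas; for the first, compare \cite{LS}.

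\begin{lem}\label{lem:simp}
There is $r_1>0$ with the following property. Let $N$ be a simplicial complex of dimension at most $m$, made of regular unit simplices, and let $\psi$ map its vertices to $C$. Suppose the vertices of each simplex $\Delta$ are sent to a set of diameter $d_\Delta\le6r_1$. Then $\psi$ extends to $N$ so as to be $cd_\Delta$-Lipschitz on each $\Delta$.
\end{lem}

\begin{proof}
Extend over one skeleton at a time. A map which is $L$-Lipschitz on each proper face of $\Delta$ is $cL$-Lipschitz on $\partial\Delta$ if $\dim\Delta\ge2$, and $(\Delta,\partial\Delta)$ is bi-Lipschitz to a ball and its boundary.
\end{proof}

\begin{lem}\label{lem:thin}
If $\nu$ is a measure on $\R$ of mass at most $V$, then every open interval of length $r$ contains a point $s$ with $\nu([s-v,s+v])\le8Vv/r$ for all $v>0$.
\end{lem}

\begin{proof}
By the Hardy--Littlewood maximal inequality, this fails on a set of measure at most $3r/4$.
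\end{proof}

In the next theorem, $\gamma$ is Lipschitz on $\{t=0\}$, and elsewhere is specified only up to an error of order $t$.

\begin{thm}[Extension with area bounds]\label{thm:ext}
There is a constant $c_1=c_1(m,\lambda)$, and for $V,h>0$ there is $\eta=\eta(m,V,h)>0$, with the following property. Let $Y$ be a compact metric space, let $t:Y\to[0,\infty)$ be $1$-Lipschitz, and let $\gamma:Y\to C$ be any map with
\[
d(\gamma(x),\gamma(y))\le L\big(d(x,y)+t(x)+t(y)\big),\qquad L\max t\le r_1.
\]
Suppose that
\[
\cH^m(\{0<t<v\})\le Vv/h\quad\text{for }0<v\le h,\qquad\cH^m_\eta(\{t\ge h\})\le V.
\]
Then there is a continuous map $g:Y\to C$ such that
\begin{enumerate}
\item $d(g(y),\gamma(y))\le c_1Lt(y)$ for all $y\in Y$;
\item $g(\{t>0\})$ is rectifiable, and its measure is at most $c_1L^mV^{1+1/m}/h$;
\item if $c_1V<h^m$, then $\cH^m(g(\{t\ge h\}))=0$.
\end{enumerate}
\end{thm}

\begin{proof}
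We will factor $g$ on $U=\{t>0\}$ through the nerve of a cover of multiplicity at most $m+1$. Only the $m$-simplices of the nerve contribute to the measure, so the task is to count them. In Steps 1--4, $c$ depends only on $m$.

\smallskip\noindent\textbf{Step 1: A fine cover.}
Let $\beta=\beta(m)>0$ be small, and put $\zeta(v)=\beta v\min\{1,v^m/V\}$ and $\eta=\zeta(h/2)/2$.

Cover $\{t\ge h\}$ by open sets $E$ meeting it, and choose numbers $\delta_E>0$ with $\diam E\le\delta_E\le\zeta(h/2)$ and $\sum\delta_E^m\le cV$. For $v=h/2,h/4,\dots$, cover $\{v\le t<2v\}$ in the same way, with $\delta_E\le\zeta(v/2)$ and $\sum\delta_E^m\le cVv/h$. Then $\delta_E\le\zeta(t(y))$ for all $y\in E$, so $t$ varies by a factor less than $2$ on each $E$. By compactness of the sets $\{v\le t\le2v\}$, there is a subcover $\cE$ of $U$ of which only finitely many members meet each set $\{t\ge v\}$, $v>0$.

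Choose points $x_E\in E$, and let $\nu_m$ be the sum of the point masses $\delta_E^m$ at $x_E$. Then
\begin{gather}
\nu_m(\{t\le v\})\le V(v):=cV\min\{1,v/h\},\label{eq:layer}\\
\delta_E\le2^{m+1}\zeta(t(x))\quad\text{if $x\in U$ and $E$ meets }B(x,t(x)/2).\label{eq:small}
\end{gather}
Let $S$ consist of the points $x_E$ and one point from each non-empty intersection $E\cap E'$. Each set $S\cap\{t\ge v\}$, $v>0$, is finite.

\smallskip\noindent\textbf{Step 2: Minimal labelings.}
A \emph{labeling} is a map $\ell:S\to S$ with $d(y,\ell(y))\le t(\ell(y))/4$ for all $y$. The identity is a labeling, and each point has finitely many possible labels. Let $n_\ell(E)$ be $0$ if $\ell$ is constant on $E\cap S$, and the number of elements of $\ell(E\cap S)$ otherwise.

Put $w_m(E)=1$. For $j=m,m-1,\dots,1$, choose a labeling $\ell_j$ which is minimal for
\begin{equation}\label{eq:cost}
\sum_Ew_j(E)\,n_\ell(E)\,\delta_E^{j-1},
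\end{equation}
and put $w_{j-1}=w_jn_{\ell_j}$. ``Minimal'' means that changing finitely many labels never decreases the sum of the finitely many terms affected. To obtain such a labeling, enumerate $\cE$, minimize the sum of the first $k$ terms, and take a pointwise subsequential limit as $k\to\infty$.

Let $\nu_j$ be the sum of the point masses $w_j(E)\delta_E^j$ at $x_E$. With $\kappa=10^{-m}/16$, we claim that
\begin{equation}\label{eq:local}
\nu_0(B(x,R))\le(4m/R)^m\,\nu_m(B(x,2R))\qquad\text{for }x\in S,\ \kappa t(x)\le R\le t(x)/8.
\end{equation}
For $s\le t(x)/4$, modify $\ell_j$ by giving the label $x$ to all of $S\cap B(x,s)$. If $E\cap S\subset B(x,s)$, then $n(E)$ becomes $0$. If $E\cap S$ misses $B(x,s)$, then $n(E)$ is unchanged. Otherwise we say that $s$ \emph{splits} $E$, and then $n(E)$ increases by at most $2$. By minimality,
\[
\sum_{E\cap S\subset B(x,s)}w_{j-1}(E)\delta_E^{j-1}\le2\sum_{s\text{ splits }E}w_j(E)\delta_E^{j-1}.
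\]
Let $q=R/m$. By \eqref{eq:small}, all the sets involved have $\delta_E\le q/4$ if $\beta$ is small. The radii which split a given $E$ lie in an interval of length $\delta_E$. For $R\le R'\le2R-q$, averaging over $s\in[R'+q/4,R'+3q/4]$ therefore gives
\[
\nu_{j-1}(B(x,R'))\le(4/q)\,\nu_j(B(x,R'+q)).
\]
Applying this $m$ times proves \eqref{eq:local}.

\smallskip\noindent\textbf{Step 3: Counting.}
Call $E$ \emph{bad} if $w_0(E)\ne0$, that is, if no $\ell_j$ is constant on $E\cap S$. In that case $w_0(E)=\prod_j\#\ell_j(E\cap S)\ge1$.

Let $v$ be a power of $2$, and let $x=x_E$ with $E$ bad and $v\le t(x)<2v$. Put $R_i=10^{-i}v/4$ for $0\le i\le m$. By \eqref{eq:local} with $R=R_m/2$, and by \eqref{eq:layer},
\begin{equation}\label{eq:bad}
v^m/c\le\nu_m(B(x,R_m))\le\nu_m(B(x,R_0))\le V(3v).
\end{equation}
Hence one of the radii $R_1,\dots,R_m$, call it $R_x$, satisfies
\[
\nu_m(B(x,10R_x))\le c\,v^{-1}V(3v)^{1/m}\,\nu_m(B(x,R_x)).
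\]
By \eqref{eq:local} again, $\nu_0(B(x,5R_x))\le c\,v^{-m-1}V(3v)^{1/m}\nu_m(B(x,R_x))$. Select disjoint balls $B(x,R_x)$ whose fivefold enlargements cover all such points $x$. They lie in $\{t\le3v\}$, so
\[
\nu_0(\{v\le t<2v\})\le c\,v^{-m-1}V(3v)^{1+1/m}.
\]
We multiply by $v^m$ and sum over $v$, obtaining two geometric series:
\begin{equation}\label{eq:count}
\sum_Ew_0(E)\,t(x_E)^m\le cV^{1+1/m}\Big(\sum_{v\le h}\frac{(v/h)^{1/m}}h+\sum_{v>h}\frac1v\Big)\le\frac{cV^{1+1/m}}h.
\end{equation}

\smallskip\noindent\textbf{Step 4: A cover of multiplicity $m+1$.}
For $1\le j\le m$ and $x\in S$, let $O_{j,x}$ be the union of those $E$ for which $\ell_j\equiv x$ on $E\cap S$. For fixed $j$ these open sets are disjoint, because members of $\cE$ which intersect share a point of $S$. By \eqref{eq:small}, $O_{j,x}\subset B(x,t(x)/3)$.

Call two bad sets equivalent if they are joined by a finite chain of bad sets in which consecutive members intersect. A \emph{cluster} is the union of an equivalence class. Distinct clusters are disjoint. Let $E$ be bad and $x=x_E$. By \eqref{eq:local}, at most $cV/t(x)^m$ bad sets have their marked point in $B(x,t(x)/8)$. By \eqref{eq:small}, the sum of their diameters is at most $c\beta t(x)\le t(x)/32$. Any set meeting $B(x,t(x)/2)$ also has diameter at most $t(x)/32$. By induction along a chain of distinct bad sets starting at $E$, the cluster of $E$ lies in $B(x,t(x)/16)$.

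The clusters and the non-empty sets $O_{j,x}$ cover $U$ and form $m+1$ disjoint families. Each of these sets $O$ lies in a ball $B(x_O,t(x_O)/3)$, where $x_O\in S$ and the centers are distinct within each family. So the cover is locally finite in $U$, and its nerve $N$ has dimension at most $m$.

An $m$-simplex of $N$ arises from a point $y$ which lies in a bad set $E$ and in sets $O_{1,x_1},\dots,O_{m,x_m}$. Then $E$ meets a member of $\cE$ on which $\ell_j\equiv x_j$, so $x_j\in\ell_j(E\cap S)$. We charge the simplex to $E$. At most $w_0(E)$ simplices are charged to each $E$.

\smallskip\noindent\textbf{Step 5: The map.}
Send the vertex $O$ of $N$ to $\gamma(x_O)$. If $y\in O$, then $t(x_O)\le3t(y)/2$ and $d(x_O,y)\le t(y)/2$, so $d(\gamma(x_O),\gamma(y))\le3Lt(y)$. Lemma \ref{lem:simp} gives an extension $\psi:N\to C$ which is $cLt(y)$-Lipschitz on every simplex whose vertices all contain $y$. Let $\chi:U\to N$ be given by a partition of unity subordinate to the cover. Put $g=\psi\circ\chi$ on $U$, and $g=\gamma$ on $\{t=0\}$.

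Then (a) holds. Together with the hypothesis on $\gamma$, it shows that $g$ is continuous at points of $\{t=0\}$. The set $g(U)$ lies in a countable union of Lipschitz images of simplices. Those of dimension less than $m$ are null, and an $m$-simplex charged to $E$ contributes at most $cL^mt(x_E)^m$. Thus \eqref{eq:count} gives (b). Finally, \eqref{eq:bad} shows that $t^m\le cV$ on every bad set. If $c_1V<h^m$ with $c_1$ large, then $\{t\ge h\}$ meets no cluster, and $\chi$ maps it into the $(m-1)$-skeleton. This proves (c).
\end{proof}

The next lemma removes a piece of a surface, provided that the piece can be mapped to a small set by a map which nearly preserves distances on its boundary.

\begin{lem}[Cutting]\label{lem:cut}
Let $X\subset C$ be compact, $L\ge1$, $\theta>0$ and $0<r\le r_1/(L^2+L)$. Let $W\subset X$ be compact with $\diam W\le Lr$ and $\cH^m(W)\le\theta r^m$. Let $u:W\to[0,\infty)$ be $1$-Lipschitz, and suppose $\{u\le2r\}$ lies in the interior of $W$ relative to $X$. Then there is $s\in(3r/2,2r)$ with the following property.

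Let $0<h\le r/2$, and let $\sigma$ be a continuous map from $\{u\le s\}$ to a normed space, with image of diameter at most $Lr$. Suppose that
\begin{enumerate}
\item $\sigma$ is $L$-Lipschitz on $\{s-h\le u\le s\}$;
\item $d(x,y)\le L(\|\sigma(x)-\sigma(y)\|+h)$ whenever $u(x)=u(y)=s$;
\item $\cH^m_\eta(\sigma(\{u\le s-h\}))\le\theta r^{m-1}h$, where $\eta>0$ depends only on $m,L,\theta,r,h$.
\end{enumerate}
Then there is a continuous $g:X\to C$ which is the identity outside $\{u<s\}$ and moves points by at most $c_Lr$, such that $g(\{u<s\})$ is rectifiable and
\[
\cH^m(g(\{u<s\}))\le c_L\theta^{1+1/m}(h/r)^{1/m}r^m.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:thin}, choose $s$ with $\cH^m(\{s-v\le u\le s\})\le16\theta r^{m-1}v$ for all $v>0$. Let $Y_0=\{u=s\}$. If $Y_0$ is empty, then $\{u<s\}$ is open and closed in $X$, and we collapse it to one of its points.

Otherwise let $w=\max\{u-s+h,0\}$, and define on $\{u\le s\}$
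\[
\rho(x,y)=\|\sigma(x)-\sigma(y)\|+\min\{d(x,y),\,w(x)+w(y)\}.
\]
Since $w$ is $1$-Lipschitz and non-negative, $\rho$ is a continuous pseudometric. Let $Y$ be the associated compact metric space. Its diameter is at most $(L+1)r$. On $Y_0$ we have $w=h$, so (b) gives $d\le L\rho$ there. Let $t$ be the $\rho$-distance to $Y_0$, and let $\gamma(y)\in Y_0\subset C$ be a $\rho$-nearest point to $y$. Then $\gamma$ satisfies the hypothesis of Theorem \ref{thm:ext}.

We have $t\ge h-w$. So for $v\le h$, the set $\{t<v\}$ lies in the image of $\{s-v<u\le s\}$. On $\{s-h\le u\le s\}$ we have $\rho\le(L+1)d$, and on $\{u\le s-h\}$ we have $\rho(x,y)=\|\sigma(x)-\sigma(y)\|$. Thus Theorem \ref{thm:ext} applies with $V=17(L+1)^m\theta r^{m-1}h$, and this choice determines $\eta$. Compose the resulting map with the quotient map onto $Y$. The composite is the identity on $Y_0$, and we extend it by the identity to the rest of $X$.
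\end{proof}

\section{Minimizing sequences}\label{sec:min}

Let $\Span$ be a non-empty collection of surfaces satisfying Axiom (a) of Definition \ref{def:span}, and let $\mm=\inf_{X\in\Span}\F(X\setminus A)$. We may assume $\emptyset\notin\Span$. If Lemma \ref{lem:cut} applies to $X\in\Span$, with $W\cap A=\emptyset$ and $r$ small in terms of $L$ and $\delta_0$, then
\begin{equation}\label{eq:compare}
\F(\{u<s\})-bc_L\theta^{1+1/m}(h/r)^{1/m}r^m\le\F(X\setminus A)-\mm.
\end{equation}
Given finitely many disjoint sets $W$, we can perform the deformations simultaneously. Then \eqref{eq:compare} holds with the sum of the left-hand sides.

\begin{lem}\label{lem:density}
There are $\bc>0$ and $r_2\in(0,1]$ with the following property. Let $X\in\Span$ with $\F(X\setminus A)\le\mm+\e$. Let $G$ be the set of $x\in X\setminus A$ such that $\cH^m(X(x,r))\ge\bc r^m$ for all $r\le\min\{r_2,d(x,A)/2\}$. Then $\cH^m(X\setminus(A\cup G))\le c\e$.
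\end{lem}

\begin{proof}
Let $x\in X\setminus(A\cup G)$ satisfy (D4), and choose $R\le\min\{r_2,d(x,A)/2\}$ with $\cH^m(X(x,R))<\bc R^m$. If $\bc<30^{-m}\alpha_m$, then (D4) shows that the opposite inequality holds at one of the radii $15^{-i}R$, $i\ge1$. The first such radius $r=r_x$ satisfies
\[
\cH^m(X(x,r))\ge\bc r^m,\qquad\cH^m(X(x,15r))<\bc(15r)^m.
\]
Apply Lemma \ref{lem:cut} with $W=X(x,3r)$, $u=d(\cdot,x)$, $\theta=15^m\bc$, $h=r/2$, $L=8$ and $\sigma$ constant. The left side of \eqref{eq:compare} is at least $(a\bc-c\,\bc^{1+1/m})r^m$, which is at least $a\bc r^m/2$ if $\bc$ is small.

Choose disjoint balls $B(x_i,3r_{x_i})$ such that the balls $B(x_i,15r_{x_i})$ cover all these points $x$. By \eqref{eq:compare}, $\sum_ia\bc r_{x_i}^m/2\le\e$. Hence $\cH^m(X\setminus(A\cup G))\le\sum_i\bc(15r_{x_i})^m\le c\e$.
\end{proof}

The following is an asymptotic form of the Reifenberg regularity used in \cite{HP}. Put $\bc'=2^{-m-1}\bc$.

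\begin{defn}
A minimizing sequence $\{X_k\}\subset\Span$ is \term{regular} if, for each $r\in(0,r_2]$ and all sufficiently large $k$, we have $\cH^m(X_k(x,r))\ge\bc'r^m$ at every $x\in X_k$ with $d(x,A)\ge2r$.
\end{defn}

\begin{prop}\label{prop:regular}
There is a regular minimizing sequence.
\end{prop}

\begin{proof}
Let $X$, $G$ and $\e$ be as in Lemma \ref{lem:density}, with $\e>0$ small, and put $h=\e^{1/(2m)}$ and $u=d(\cdot,A\cup G)$. By Lemma \ref{lem:thin} there is $s\in(h,2h)$ with $\cH^m(X\cap\{s<u\le s+v\})\le c\e v/h$ for all $v>0$. Apply Theorem \ref{thm:ext} with $Y=X$, $\gamma$ the inclusion, $V=c\e$ and
\[
t=\min\{h,\max\{u-s,0\}\}.
\]
(If $A\cup G$ is empty, take $t\equiv h$.) The resulting map $g$ fixes $\{u\le s\}$ and moves points by at most $c_1h$. The set $g(\{t>0\})$ has measure at most $c\e^{1+1/m}/h\le c\e$. Since $c_1V<\e^{1/2}=h^m$, the set $g(\{t=h\})$ is null.

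By Axiom (a), $g(X)$ contains some $X'\in\Span$. We have
\[
\mm\le\F(X'\setminus A)\le\F(g(X)\setminus A)\le\mm+c\e.
\]
So $\cH^m(g(X)\setminus X')\le c\e$, and therefore $\cH^m(X\setminus X')\le c\e$. Since $X'=(X')^\dagger$, it lies in the closure of $g(\{t<h\})$, hence in $\cN(A\cup G,ch)$.

Fix $r\le r_2$, and let $\e$ be so small that $ch\le r/2$. If $x\in X'$ and $d(x,A)\ge2r$, then some $x'\in G$ lies within $r/2$ of $x$. Thus
\[
\cH^m(X'(x,r))\ge\cH^m(X(x',r/2))-c\e\ge\bc(r/2)^m-c\e.
\]
The sets $X'$ obtained from a sequence $\e\to0$ are as required.
\end{proof}

We now fix a regular minimizing sequence $\{X_k\}$. We assume that its members are isometrically embedded in a compact metric space $\Omega$, that $X_k\to X_0$ there, and that the copies $A_k\subset X_k$ of $A$ converge to a set $A_0$. For Theorem \ref{thm:main} we take $\Omega=C$ and $A_k=A_0=A$. For Theorem \ref{thm:noncompact}, $\Omega$ is constructed in \S\ref{sec:lsc}, and $\F$ is defined on $\Omega$ because it depends only on the metric. In both cases all deformations take place in $C$.

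Passing to a subsequence, the measures $\mu_k=\F\lfloor_{X_k\setminus A_k}$ converge weakly to a measure $\mu$ on $\Omega$ of mass $\mm$. Put $\bc_0=2^{-m}a\bc'$. If $p\in X_0\setminus A_0$ and $r\le\min\{r_2,d(p,A_0)/2\}$, regularity at the scale $r/2$ gives
\begin{equation}\label{eq:lower}
\mu_k(B(p,r))\ge\bc_0r^m\ \text{ for large }k,\qquad\text{and hence}\qquad\mu(B(p,r))\ge\bc_0r^m.
\end{equation}
By (D1), $\cH^m\le c\mu$ on $X_0\setminus A_0$. In particular $\cH^m(X_0\setminus A_0)<\infty$.

Let $R\subset X_0\setminus A_0$ be compact. Call $p\in R$ \term{good for $R$} if $\Theta^*(\mu,p)<\infty$ and $\mu(B(p,r)\setminus R)=o(r^m)$. By (D1) and (D3), $\cH^m$-a.e.\ $p\in R$ is good. At a good point, \eqref{eq:lower} implies
\begin{equation}\label{eq:near}
\sup_{q\in X_0(p,r)}d(q,R)=o(r).
\end{equation}
Indeed, if $d(q,R)\ge\delta r$ with $\delta\le1$, then $B(q,\delta r/2)\subset B(p,2r)\setminus R$ has $\mu$-measure at least $\bc_0(\delta r/2)^m$.

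\begin{lem}\label{lem:nocut}
Fix $p\in X_0\setminus A_0$, $L$, $\theta$, $\delta$, and a radius $r$ which is small in terms of $p$ and $L$. Suppose that for infinitely many $k$, Lemma \ref{lem:cut} applies to $X_k$ with $h=\delta r$ and $X_k(p,r)\subset\{u<s\}$. Then $\bc_0\le bc_L\theta^{1+1/m}\delta^{1/m}$.
\end{lem}

\begin{proof}
For large $k$, $W$ meets $B(p,r)$ and has diameter at most $Lr$, so it misses $A_k$. Combine \eqref{eq:compare} with \eqref{eq:lower}, and let $k\to\infty$.
\end{proof}

We will use Bate's theorem \cite[Theorem 1.2]{Bate}: \emph{there is $L_0=L_0(m)$ with the following property. Let $P$ be a compact purely unrectifiable metric space of finite measure, with positive lower $m$-density almost everywhere. For every $\e>0$ there is an $L_0$-Lipschitz map $\sigma:P\to\ell_\infty^N$, for some $N$, such that $\cH^m(\sigma(P))<\e$ and $\big|\|\sigma(x)-\sigma(y)\|-d(x,y)\big|<\e$ for all $x,y\in P$.}

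\begin{thm}[Rectifiability]\label{thm:rect}
The set $X_0\setminus A_0$ is rectifiable.
\end{thm}

\begin{proof}
If not, it contains a compact purely unrectifiable set $P$ of positive measure on which $\Theta^*(\mu,\cdot)$ is bounded. By (D2), $\mu$ is at most a constant multiple of $\cH^m$ on $P$. So by \eqref{eq:lower}, $P$ has positive lower density at each of its good points, and Bate's theorem applies.

Fix a good point $p$, and $\theta$ such that for all small $r$ we have $\cH^m(X_k(p,3r))\le\theta r^m$ for large $k$. Let $0<\delta\le1/2$. For small $r$,
\[
X_0(p,3r)\subset\cN(P,\delta r),\qquad L_0^m\cH^m(X_0(p,3r)\setminus P)<\theta\delta r^m/2.
\]
Take $\sigma$ from Bate's theorem with $\e<\min\{\delta r,\theta\delta r^m/2\}$. Extend it coordinatewise to an $L_0$-Lipschitz map on $\Omega$. For $x,y\in\cN(P,\delta r)$,
\[
d(x,y)\le\|\sigma(x)-\sigma(y)\|+(2L_0+3)\delta r.
\]
Let $h=\delta r$ and $L=6L_0+6$, and let $\eta$ be as in Lemma \ref{lem:cut}. Since $\cH^m(\sigma(X_0(p,3r)))<\theta r^{m-1}h$, this image has an open neighborhood $O$ with $\cH^m_\eta(O)\le\theta r^{m-1}h$.

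For large $k$, the set $W=X_k(p,3r)$ lies in $\cN(P,\delta r)\cap\sigma^{-1}(O)$. So Lemma \ref{lem:cut} applies with $u=d(\cdot,p)$, and Lemma \ref{lem:nocut} gives $\bc_0\le bc_L\theta^{1+1/m}\delta^{1/m}$. As $L$ and $\theta$ do not depend on $\delta$, this is false for small $\delta$.
\end{proof}

\section{Lower semicontinuity}\label{sec:lsc}

\begin{thm}\label{thm:lsc}
Suppose that $\F$ is elliptic on $\Omega$ and the $X_k$ are rectifiable, or that $\F$ is fully elliptic on $\Omega$. Then $\F(X_0\setminus A_0)\le\mm$.
\end{thm}

Near a typical point of a chart, $X_k$ must project essentially onto a small disc, since otherwise the cutting lemma would remove it at little cost. Ellipticity then bounds the density of $\mu$ from below.

\begin{proof}
By Theorem \ref{thm:rect}, it suffices to show that $\F(R)\le\mu(R)$ for the image $R\subset X_0\setminus A_0$ of a chart $\phi:K\to\Omega$. Extend $\phi^{-1}$ to a Lipschitz map $\pi:\Omega\to\R^m$. For a.e.\ $z\in K$, the point $p=\phi(z)$ is good for $R$ and Definition \ref{def:ell} provides a norm $\|\cdot\|$. Rescale the norm so that $\pi$ is $1$-Lipschitz, and let $\Lambda\ge1$ be a Lipschitz constant for $\phi$. Put
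\[
W_{k,r}=X_k(p,4\Lambda r),\qquad Z_{k,r}=W_{k,r}\cap\pi^{-1}(D_r).
\]

\smallskip\noindent\textbf{Claim.} For each small $r$, the map $\pi:Z_{k,r}\to D_r$ is essential for all large $k$.

\smallskip
Let $L=8\Lambda$. Choose $\theta$ such that for all small $r$ we have $\cH^m(W_{k,r})\le\theta r^m$ for large $k$. Then choose $\delta\le1/4$ with $bc_L\theta^{1+1/m}\delta^{1/m}<\bc_0$, and put $h=\delta r$. By \eqref{eq:near}, if $r$ is small and $k$ is large, then $W=W_{k,r}$ lies in $\cN(R,h)$. Consequently
\[
d(x,y)\le\Lambda\|\pi(x)-\pi(y)\|+4\Lambda h\qquad\text{for }x,y\in W\cup\{p\}.
\]
Put $u=\|\pi-z\|$ on $W$. Taking $y=p$ shows that $\{u\le2r\}\subset B(p,3\Lambda r)$, so this set lies in the relative interior of $W$. Let $s$ be given by Lemma \ref{lem:cut}. Then $s-h>r$ and $X_k(p,r)\subset\{u<s\}$.

Suppose $\pi$ is not essential on $Z_{k,r}=\{u\le r\}$. Then there is a continuous map $\pi'$ on $W$ which equals $\pi$ on $\{u\ge r\}$ and sends $\{u\le r\}$ to $\partial D_r$. Define $\sigma=\pi$ on $\{s-h\le u\le s\}$. On $\{u\le s-h\}$, let $\sigma$ be $\pi'$ followed by radial projection from $z$ onto $\partial D_{s-h}$. This map is continuous, and it satisfies all the hypotheses of Lemma \ref{lem:cut} because $\partial D_{s-h}$ is $\cH^m$-null. By Lemma \ref{lem:nocut} and the choice of $\delta$, this happens for only finitely many $k$. The claim follows.

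\smallskip
Let $r_i\to0$. Choose $k_i$ so large that $Z_i=Z_{k_i,r_i}$ satisfies the claim, lies in $\cN(X_0(p,4\Lambda r_i),r_i^2)$, and has
\[
\F(Z_i)\le\mu\big(B(p,4\Lambda r_i)\cap\pi^{-1}(D_{r_i})\big)+r_i^{m+1}.
\]
The last condition can be met by weak convergence, since the set on the right is closed. By \eqref{eq:near}, the $Z_i$ are admissible in Definition \ref{def:ell}. As $p$ is good for $R$, we obtain
\[
\F(\phi(K\cap D_{r_i}))\le\F(Z_i)+o(r_i^m)\le\mu(\phi(K\cap D_{r_i}))+o(r_i^m).
\]
By Lebesgue's differentiation theorem, the density of $\pi_\#(\F\lfloor_R)$ with respect to Lebesgue measure is a.e.\ at most that of $\pi_\#(\mu\lfloor_R)$. The first of these measures is absolutely continuous, so $\F(R)\le\mu(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a regular minimizing sequence, and pass to a subsequence converging in $C$ to a set $X_0$. By Theorems \ref{thm:rect} and \ref{thm:lsc}, $X_0\setminus A$ is rectifiable and $\F(X_0\setminus A)\le\mm$. By Axiom (b), $X_0$ contains an element of $\Span$, and this element is a minimizer.

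If $X$ is any minimizer, Lemma \ref{lem:density} with $\e=0$ shows that $G$ has full measure in $X\setminus A$. Since $G$ is relatively closed and $X=X^\dagger$, we have $G=X\setminus A$. This is the density bound. The constant sequence $X$ is therefore regular, and $X$ is rectifiable by Theorem \ref{thm:rect}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:noncompact}]
By Lemma \ref{lem:cech}(a), the infimum equals $\mm$ for the collection of surfaces spanning $\cL$, and this collection satisfies Axiom (a). Take a regular minimizing sequence. Replace $X_k$ by the set of its points which can be joined to $A$ by a chain in $X_k$ with steps of length at most $1$. This set is open and closed in $X_k$, so it is a retract of $X_k$ and still spans $\cL$. Since $r_2\le1$, the sequence remains regular.

Let $r\le r_2$. For large $k$, at most $(\mm+1)/(a\bc'r^m)$ disjoint balls of radius $r$ can be centered in $X_k\setminus\cN(A,2r)$. As $A$ is compact, the $X_k$ are uniformly totally bounded. By the chain condition their diameters are then bounded. Gromov's compactness theorem \cite{Gro81} gives isometric embeddings $\iota_k:X_k\to\Omega$ of a subsequence into one compact metric space. We may assume that $\iota_k(X_k)\to X_0$ and that $\iota_k|_A\to\iota_0$ uniformly. Put $A_0=\iota_0(A)$.

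By Proposition \ref{prop:ell} and Theorems \ref{thm:rect} and \ref{thm:lsc}, $X_0\setminus A_0$ is rectifiable and $\F(X_0\setminus A_0)\le\mm$. By Lemma \ref{lem:cech}(b), $\iota_0:A\to X_0$ sends $\cL$ to zero.

For $y\in X_0$, choose $x_k\in X_k$ with $\iota_k(x_k)\to y$, and assign to $y$ the class of $(x_k)$ in $C^\omega$. (We take subsequences only in the sense of re-indexing, so $\omega$ is unchanged.) This is an isometric embedding which sends $\iota_0(x)$ to $x$ for $x\in A$. Composing with the retraction gives a $1$-Lipschitz map $\Phi:X_0\to C$ with $\Phi\circ\iota_0=\id_A$. Then $\Phi(X_0)$ spans $\cL$, is rectifiable away from $A$, and satisfies
\[
\F(\Phi(X_0)\setminus A)\le\F(X_0\setminus A_0)\le\mm.
\]
So $\Phi(X_0)^\dagger$ is a minimizer.
\end{proof}

\section{An ambient space with no minimizer}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $D\subset\R^m$ be the open unit ball and $A=\partial D\times\{(0,0)\}\subset\R^{m+2}$. Choose disjoint closed balls $B_i\subset D$, locally finite in $D$ and accumulating at every point of $\partial D$, whose radii satisfy $\sum\rho_i^{m-1}<\infty$. Let $f_i$ be the conical function of height $1$ supported on $B_i$. Put $u=\sum_if_i$ and $u_k=\sum_{i\le k}f_i$. For a strictly decreasing sequence $\e_k\to0$, define
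\[
\Gamma=\{(x,u(x),0):x\in D\},\qquad\Gamma_k=\{(x,u_k(x),\e_k(1-|x|)):x\in D\}.
\]
The areas $S_k$ of the graphs of $u_k$ increase to $S=\cH^m(\Gamma)<\infty$, and
\[
S_k+\Big(\sqrt{1+\e_k^2}-1\Big)\,\Big|D\setminus\bigcup_iB_i\Big|\le\cH^m(\Gamma_k)\le(1+\e_k^2)^{m/2}S.
\]
We let $\e_k$ decrease so slowly that $\cH^m(\Gamma_k)>S$ for all $k$. Then $\cH^m(\Gamma_k)\to S$, and each $\Gamma_k\cup A$ spans. The closure of $\Gamma$ is $\Gamma\cup(\partial D\times[0,1]\times\{0\})$, whose measure exceeds $S$. The set $C_0=\overline\Gamma\cup\bigcup_k\Gamma_k$ is compact.

\smallskip\noindent\textbf{No minimizer.}
Suppose a compact set $X$ with $A\subset X\subset C_0$ contains neither $\Gamma$ nor any $\Gamma_k$. It omits the point of $\Gamma$ over some $x_0\in D$. Hence it omits the point of $\Gamma_k$ over $x_0$ for all $k\ge k_0$, say. For $k<k_0$ it omits the point of $\Gamma_k$ over some $x_k$. Map $X$ to $\overline D$ by projection, followed on each $\Gamma_k$ with $k<k_0$ by a homeomorphism of $\overline D$ which fixes $\partial D$ and takes $x_k$ to $x_0$. Each $\Gamma_k$ is relatively open in $C_0$, with closure $\Gamma_k\cup A$, so this map is continuous. It omits $x_0$. Thus $X$ retracts onto $A$ and does not span.

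So every spanning set in $C_0$ contains $\overline\Gamma$ or some $\Gamma_k$. The infimum is therefore $S$, and it is not attained.

\smallskip\noindent\textbf{Connectivity.}
Let $Q\supset C_0$ be a cube, and let $\cT$ be a triangulation of $Q\setminus C_0$ obtained by subdividing the Whitney cubes. The diameter of each simplex is comparable to its distance from $C_0$. Up to similarity, the simplices meeting a given one form one of finitely many complexes. Let $C$ be the union of $C_0$ and the $(m-1)$-skeleton of $\cT$. Then $C$ is compact, and $X^\dagger\subset C_0$ for every compact $X$ with $A\subset X\subset C$. By Lemma \ref{lem:cech}(a), the infimum in $C$ is still $S$ and is still not attained.

It remains to fill an $L$-Lipschitz map $\gamma:\partial I\to C$, where $I=[0,1]^{j+1}$ and $j\le m-2$. Extend it to a $cL$-Lipschitz map $\gamma:I\to Q$, and put $\tau=d(\gamma(\cdot),C_0)$. Let $M$ be a large constant.

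If $\max\tau\ge ML$, then $\gamma(I)$ is very small compared with the nearby simplices of $\cT$. Their $(m-1)$-skeleton is a Lipschitz neighborhood retract, with constants which are uniform after rescaling. We compose $\gamma$ with the retraction.

Suppose instead that $\tau\le ML$. Triangulate $\{\tau>0\}\subset I$ by the Whitney method, using simplices of finitely many shapes and of diameter comparable to $\e\tau/L$. If the constant $\e$ is small, $\gamma$ maps each vertex star into the open star of a vertex of $\cT$. Let $\gamma'$ be a simplicial approximation to $\gamma$ on $\{\tau>0\}$, and put $\gamma'=\gamma$ on $\{\tau=0\}$. Since $j+1\le m-1$, the image of $\gamma'$ lies in $C$. The map $\gamma'$ is $cL$-Lipschitz on each simplex, and $|\gamma'-\gamma|\le c\tau$, so it is $cL$-Lipschitz on $I$. When $\tau(x)>0$, the point $\gamma'(x)$ lies in the smallest closed simplex containing $\gamma(x)$. So the linear homotopy from $\gamma$ to $\gamma'$ on $\partial I$ stays in $C$, and it is $cL$-Lipschitz because $\tau\le ML$. This homotopy, followed by $\gamma'$, is the required filling.
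\end{proof}

\end{document}
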